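\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
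\DeclareMathOperator*{\Av}{Av}

\begin{document}

\title[Singular masas in crossed products]{Isomorphism classes of singular masas in crossed products of irrational rotation algebras and of positive entropy actions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\theta,\theta'$ be irrational and let $A,B\in SL_2(\Z)$ be hyperbolic. We show that $\cA_\theta\rtimes_A\Z$ and $\cA_{\theta'}\rtimes_B\Z$ admit an isomorphism respecting the subalgebras $C^*(\Z)$ exactly when $A=SB^{\pm1}S^{-1}$ and $\theta'=\det(S)\theta \pmod\Z$ for some $S\in GL_2(\Z)$. For $\theta$ outside a quadratic field the same holds for the von Neumann crossed products, although these are all isomorphic. Finally, we consider the conjecture of Neshveyev and St\o rmer that the masa $L(G)\subseteq L^\infty(X)\rtimes G$ determines a free weakly mixing action of an abelian group. We prove it for all actions of positive entropy and for a generic transformation. Their conjecture that entropy is an invariant of this masa follows in full generality.
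\end{abstract}

\maketitle

\section{Introduction}

Fix an irrational number $\theta$. The irrational rotation algebra $\cA_\theta$ has two universal unitary generators, subject to
$$U_2U_1=e^{2\pi i\theta}U_1U_2 .$$
Each $A\in SL_2(\Z)$ defines an automorphism $\alpha_A$ which permutes the normalized monomials in $U_1,U_2$ as $A$ permutes $\Z^2$ \cite{Wat,Bre}. We write $\cR_\theta$ for the weak closure of $\cA_\theta$ in the tracial representation, and $\cA_\theta\rtimes_A\Z$ and $\cR_\theta\rtimes_A\Z$ for the two crossed products. We call $A$ \emph{hyperbolic} if $|\tr(A)|>2$, and then $\lambda_A$ denotes its eigenvalue of modulus greater than one.

B\"onicke, Chakraborty, He and Liao \cite{BCHL} classified the $C^*$-algebras $\cA_\theta\rtimes_A\Z$ for $A$ of infinite order. These remember $\pm\theta$ modulo $\Z$, but of the matrix they retain only the Smith normal form of $I-A^{-1}$. The von Neumann algebras remember nothing, since all of them are the hyperfinite II$_1$ factor \cite{Con}. In this paper we show that the lost information is recorded by the position of the abelian subalgebra generated by the group. An \emph{isomorphism of pairs} is a $*$-isomorphism of the larger algebras that maps one subalgebra onto the other.

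\begin{thm}[Theorem \ref{thm:Cstar}]\label{thm:A}
Suppose that $\theta,\theta'$ are irrational and $A,B\in SL_2(\Z)$ are hyperbolic. The following are equivalent:
\begin{enumerate}
\item the pairs $(\cA_\theta\rtimes_A\Z,C^*(\Z))$ and $(\cA_{\theta'}\rtimes_B\Z,C^*(\Z))$ are isomorphic;
\item $A=SB^{\pm1}S^{-1}$ and $\theta'=\det(S)\theta\pmod\Z$ for some $S\in GL_2(\Z)$.
\end{enumerate}
\end{thm}

\begin{thm}[Theorem \ref{thm:Wstar}]\label{thm:B}
For $\theta,\theta',A,B$ as above, the following are equivalent:
\begin{enumerate}
\item the pairs $(\cR_\theta\rtimes_A\Z,L(\Z))$ and $(\cR_{\theta'}\rtimes_B\Z,L(\Z))$ are isomorphic;
\item $(\cR_\theta,\alpha_A)$ is conjugate to $(\cR_{\theta'},\alpha_B)$ or to $(\cR_{\theta'},\alpha_B^{-1})$.
\end{enumerate}
If $\theta\notin\Q(\lambda_A)$, they are also equivalent to condition (2) of Theorem \ref{thm:A}.
\end{thm}

The commutative version of this question is a problem of Neshveyev and St\o rmer \cite{NS}. For a free weakly mixing action of a countable abelian group $G$ on a probability space $X$, the algebra $L(G)$ is a singular maximal abelian subalgebra (masa) of the hyperfinite factor $L^\infty(X)\rtimes G$. They conjectured that this masa determines the group and the action. They proved this for isomorphisms that also respect the Cartan subalgebras $L^\infty(X)$ up to inner conjugacy. They also proposed the weaker conjecture that the masa determines the entropy.

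For non-abelian groups with infinite conjugacy classes, rigidity theorems of this kind were obtained by Popa \cite{Pop06} and by Chifan and Das \cite{CD}. In the original abelian setting we know of no earlier result that separates even the masas of two Bernoulli shifts over $\Z$. All of these masas have the same bimodule, so the Puk\'anszky invariant and its refinements in \cite{NS} do not distinguish them.

Our main result settles the first conjecture in positive entropy, and hence the second one completely. All actions on measure spaces below preserve a standard probability measure.

\begin{thm}[Theorem \ref{thm:NS}]\label{thm:C}
Let $G\curvearrowright X$ be a free weakly mixing action of a countably infinite abelian group. Assume that
\begin{enumerate}
\item[(a)] the action has positive entropy, or
\item[(b)] the representation of $G$ on $L^2_0(X)\otimes L^2_0(X)$ has spectral multiplicity at most two.
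\end{enumerate}
Then for any action $H\curvearrowright Y$ of a countable abelian group, the following are equivalent:
\begin{enumerate}
\item the pairs $(L^\infty(X)\rtimes G,L(G))$ and $(L^\infty(Y)\rtimes H,L(H))$ are isomorphic;
\item the actions are conjugate with respect to some isomorphism $H\cong G$.
\end{enumerate}
In case (a), every isomorphism of pairs is composed of a conjugacy, a dual automorphism and conjugation by a unitary in $L(G)$.
\end{thm}

\begin{cor}[Corollary \ref{cor:entropy}]
Free weakly mixing actions of countably infinite abelian groups with isomorphic pairs have the same entropy.
\end{cor}

For $G=\Z$, a generic transformation is weakly mixing and satisfies (b) \cite{Age,Ryz}. We do not settle the first conjecture for the actions of zero entropy that fail (b). Nor do we make condition (2) of Theorem \ref{thm:B} explicit when $\theta\in\Q(\lambda_A)$.

We now indicate the proofs. The pair determines the moments
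$$\tau(x_1\,bx_2b^*\,x_3\,bx_4b^*)\qquad(b\text{ a unitary in the masa}),$$
and we compute them in both crossed product decompositions, with $b$ running through the second group. In the second decomposition they are large, because the coefficient algebra is commutative, or commutative up to scalars. In the first decomposition they are controlled by a form of the Gowers norm $(\sum_g|\hat b(g)|^4)^{1/4}$ \cite{Gow}. For Theorem \ref{thm:C} this forces each $b$ to be a multiple of a group element. The independence needed for the computation comes from Austin's weak Pinsker theorem \cite{Aus}.

Several other ideas are borrowed. Recovering a group from the size of Fourier coefficients is in the spirit of the heights of Ioana, Popa and Vaes \cite{IPV}. The support argument in Section 3 is modelled on Popa's asymptotic orthogonality \cite{Pop83}, and it is followed by a simple case of his intertwining method \cite{Pop06}. The arithmetic of asymptotic commutation for $\alpha_A$ goes back to Benatti, Narnhofer and Sewell \cite{BNS}.

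Section 2 collects the background. Theorem \ref{thm:B} is proved in Section 3 and Theorem \ref{thm:A} in Section 4. Section 5, which uses only Section 2.1, contains the proof of Theorem \ref{thm:C}.

\section{Preliminaries}

\subsection{Crossed products by abelian groups}

Let $G$ be a countably infinite abelian group, written additively. Let $\sigma$ be a trace preserving action of $G$ on a tracial von Neumann algebra $(\cP,\tau)$ with separable predual. Put $\cM=\cP\rtimes G$, with canonical unitaries $u_g$, and $\cD=L(G)=L^\infty(\widehat G)$. We write $E_\cP$ and $E_\cD$ for the trace preserving expectations, $\ip{x,y}=\tau(y^*x)$, and $L^2_0(\cP)=L^2(\cP)\ominus\C$.

The dual action is $\hat\sigma_s(pu_g)=s(g)pu_g$, where $s\in\widehat G$. It acts on $\cD$ by translations, and its eigenvectors in $\cD$ are the multiples of the $u_g$. For $b\in\cD$ and a finite set $F\subseteq G$, put $\hat b(g)=\tau(bu_g^*)$ and $b^F=b-\sum_{g\in F}\hat b(g)u_g$. Note that
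\begin{equation}\label{eq:trunc}
\|b_n-b_n^F\|\to0\quad\text{whenever }b_n\to0\text{ weakly}.
\end{equation}
The symbol $\Av$ denotes a limit of averages along a fixed F\o lner sequence.

The action is \emph{weakly mixing} if it has no eigenvector in $L^2_0(\cP)$. Equivalently, some sequence $\sigma_{g_n}$ tends weakly to $0$ on $L^2_0(\cP)$. The following is well known (cf.\ \cite{NS}).

\begin{lem}\label{lem:singular}
If $\sigma$ is weakly mixing, then $\cD$ is a singular masa, that is, it contains every unitary of $\cM$ that normalizes it. The converse holds if $\cP$ is abelian.
\end{lem}
\begin{proof}
We have $\|E_\cD(xu_{g_n}y)\|_2\to0$ whenever $E_\cD(x)=E_\cD(y)=0$, as one checks on elements $pu_g$ with $\tau(p)=0$. If a unitary $z$ normalizes $\cD$, then
$$1=\|E_\cD(zu_{g_n}z^*)\|_2\longrightarrow\|E_\cD(z)E_\cD(z)^*\|_2 ,$$
so $z\in\cD$. Conversely, let $\cD$ be singular. Invariant unitaries of $\cP$ lie in $\cP\cap\cD=\C$, so $\sigma$ is ergodic. If $\cP$ is abelian, an eigenfunction is then a multiple of a unitary normalizing $\cD$, hence constant.
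\end{proof}

\begin{defn}
Let $\cQ\rtimes H$ be a second crossed product, with canonical unitaries $v_h$. An isomorphism $\Phi:\cQ\rtimes H\to\cP\rtimes G$ is \emph{standard} if there are a unitary $b\in\cD$ and an isomorphism $\delta:H\to G$ such that
$$\Phi(\cQ)=b\cP b^*\qquad\text{and}\qquad\Phi(v_h)\in\T u_{\delta(h)}\quad(h\in H).$$
\end{defn}

In that case $\Ad(b^*)\circ\Phi$ restricts to a conjugacy of the two actions. It differs from the isomorphism induced by this conjugacy by a dual automorphism.

\subsection{Irrational rotation algebras}

Put $e(x)=e^{2\pi ix}$. For $k,\ell\in\Z^2$ let $\ell\wedge k=\ell_2k_1-\ell_1k_2$ and $U_\ell=e(\ell_1\ell_2\theta/2)U_1^{\ell_1}U_2^{\ell_2}$. Then
$$U_\ell U_k=e(\theta\,\ell\wedge k/2)\,U_{\ell+k}=e(\theta\,\ell\wedge k)\,U_kU_\ell,\qquad\alpha_A(U_\ell)=U_{A\ell}.$$
The monomials of $\cA_{\theta'}$ will be denoted by $V_k$.

We use the following facts \cite{PV,Rie81}, \cite[Theorem 8.3]{Rie88}.
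\begin{itemize}
\item If $\cA_\theta\cong\cA_{\theta'}$, then $\theta'=\pm\theta\pmod\Z$.
\item The map $\ell\mapsto[U_\ell]_1$ is an isomorphism $\Z^2\to K_1(\cA_\theta)$.
\item Unitaries of $\cA_\theta$ with the same $K_1$-class are homotopic.
\end{itemize}

Let $A$ be hyperbolic, and let $w$ be the implementing unitary. Both $\cA_\theta$ and $\cA_\theta\rtimes_A\Z$ have a unique tracial state \cite[Section 2]{BCHL}. The elements $U_\ell w^j$ form an orthonormal basis of $L^2(\cR_\theta\rtimes_A\Z)$. Nonzero vectors of $\Z^2$ have infinite $A$-orbits. Hence $\alpha_A$ is mixing, $\cD=L(\Z)$ is a singular masa, and
\begin{equation}\label{eq:coarse}
E_\cD(U_\ell^*dU_\ell)=\tau(d)1\qquad(d\in\cD,\ \ell\neq0).
\end{equation}
Moreover, $\cR_\theta$ has trivial relative commutant in $\cR_\theta\rtimes_A\Z$. Indeed, for an element commuting with $\cR_\theta$, the modulus of the coefficient of $U_\ell w^j$ is invariant under translating $\ell$ by $(I-A^j)\Z^2$. So it vanishes for $j\ne0$, and $\cR_\theta$ is a factor.

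\subsection{Hyperbolic matrices}

Let $A$ be hyperbolic and $\lambda=\lambda_A$. Since $\lambda$ is irrational, $A$ has no eigenvector in $\Z^2$.

\begin{lem}\label{lem:sep}
For each finite set $E\subseteq\Z^2\setminus\{0\}$ there is $N$ with the following property. Suppose that $\ell_1,\dots,\ell_4\in E$, that $|n_i-n_j|>N$ for $i\in\{1,2\}$ and $j\in\{3,4\}$, and that
$$A^{n_1}\ell_1-A^{n_2}\ell_2=A^{n_3}\ell_3-A^{n_4}\ell_4 .$$
Then both sides are zero.
\end{lem}
\begin{proof}
Let $\xi$ be a nonzero linear functional on $\R^2$ with $\xi\circ A=\lambda\xi$. It is injective on $\Z^2$. The nonzero numbers among $|\xi(\ell)-\lambda^{-j}\xi(\ell')|$, where $\ell,\ell'\in E$ and $j\ge0$, lie in an interval $[C^{-1},C]$ with $C\geq1$. If the common value $m$ of the two sides is nonzero, then $|\xi(m)|$ is within a factor $C$ of both $|\lambda|^{\max(n_1,n_2)}$ and $|\lambda|^{\max(n_3,n_4)}$. This is impossible once $|\lambda|^N>C^2$.
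\end{proof}

The next lemma is the quadratic case of a classical theorem of Hardy and Pisot.

\begin{lem}\label{lem:pisot}
If $e(\theta\,k\wedge A^n\ell)\to1$ as $n\to+\infty$ for some nonzero $k,\ell\in\Z^2$, then $\theta\in\Q(\lambda)$. Conversely, if $\theta\in\Q(\lambda)$, there is $N\ge1$ such that this convergence holds for all $k\in\Z^2$ and $\ell\in N\Z^2$.
\end{lem}
\begin{proof}
The integers $r_n=k\wedge A^n\ell$ satisfy $r_{n+2}=\tr(A)r_{n+1}-r_n$. For $k,\ell\ne0$, no two consecutive ones vanish. Write $\theta r_n=p_n+\varepsilon_n$ with $p_n\in\Z$ and $\varepsilon_n\to0$. For large $n$, both $p_n$ and $\varepsilon_n$ satisfy the recurrence, so $\varepsilon_{n+1}=\lambda^{-1}\varepsilon_n$. Hence
$$\theta=\frac{p_{n+1}-\lambda^{-1}p_n}{r_{n+1}-\lambda^{-1}r_n}\in\Q(\lambda).$$
Conversely, if $N\theta=p+q\lambda$ with $p,q\in\Z$, then $N\theta r_n-pr_n-qr_{n+1}=q(\lambda r_n-r_{n+1})\to0$.
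\end{proof}

\section{Isomorphism classes of $(\cR_\theta\rtimes_A\Z,L(\Z))$}

Throughout this section $\theta,\theta'$ are irrational and $A,B$ are hyperbolic. We write $\cP=\cR_\theta$, $\cM=\cP\rtimes_A\Z$ and $\cD=\{w\}''$. The dual group is $\T$, so that $\hat\sigma_s(w)=sw$.

We begin with an estimate that involves only this one decomposition.

\begin{lem}\label{lem:AOP}
Let $z_i=U_{m_i}w^{k_i}$ with $m_i\neq0$, for $i=1,2$. There is $j_0\in\Z$ with the following property. If $x\in\cM$ satisfies $E_\cD(x)=0$ and $\|x\|_2\le1$, and if $b_n\in\cD$ are unitaries tending weakly to $0$, then the elements $y_n=b_n^*xb_n$ satisfy
$$|\ip{y_nz_1,z_2y_n}|\le\|E_\cP(y_nw^{-j_0})\|_2+o(1).$$
\end{lem}
\begin{proof}
There is at most one $j_0$ with $A^{j_0}m_1=m_2$. If there is none, put $j_0=0$.

Both sides are $\|\cdot\|_2$-continuous in $x$, uniformly in $n$. So we may assume that $x$ is a linear combination of elements $U_\ell w^k$, with $|k|\le L$ and with $\ell$ in a finite set $E\subseteq\Z^2\setminus\{0\}$. We may also assume that $m_1,m_2\in E$ and $|k_1|,|k_2|\le L$. Take $N$ from Lemma \ref{lem:sep} and let $F=[-N-2L,N+2L]\cap\Z$. By \eqref{eq:trunc} we may replace $y_n$ by $y=(b_n^F)^*xb_n^F$. This element lies in the closed span of the basis vectors
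$$U_{A^p\ell}\,w^j,\qquad\ell\in E,\quad|p|>N+L,\quad|j-p|>N+L .$$

Let $\gamma=U_{A^p\ell}w^j$ and $\gamma'=U_{A^{p'}\ell'}w^{j'}$ be two such vectors with $\ip{\gamma z_1,z_2\gamma'}\ne0$. Then $j+k_1=j'+k_2$ and
$$A^p\ell-A^{p'+k_2}\ell'=m_2-A^jm_1 .$$
Since $p'+k_2-j=p'-j'+k_1$, both exponents on the left are at distance more than $N$ from both $0$ and $j$. Lemma \ref{lem:sep} gives $A^jm_1=m_2$, so $j=j_0$. Therefore
$$\ip{yz_1,z_2y}=\ip{E_\cP(yw^{-j_0})w^{j_0}z_1,\,z_2y},$$
and the claim follows from the Cauchy--Schwarz inequality.
\end{proof}

Now suppose that we are given an isomorphism of pairs, and use it to identify the two factors. Thus $\cM=\cQ\rtimes_B\Z$, where $\cQ=\cR_{\theta'}$ and the implementing unitary $v$ generates $\cD$. The traces agree because $\cM$ is a factor.

\begin{prop}\label{prop:inner}
For every $s\in\T$ there is a unitary $d_s\in\cM$ such that $\Ad(d_s)\circ\hat\sigma_s$ fixes $\cQ$ pointwise.
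\end{prop}
\begin{proof}
Put $y_{k,n}=v^{-n}V_kv^n=V_{B^{-n}k}$ and $z=V_1$. These unitaries commute up to scalars, so $|\ip{y_{k,n}z,zy_{k,n}}|=1$. We have $E_\cD(z)=0$. Let $z'$ be a finite part of the expansion of $z$ in the basis $U_mw^j$, with $\|z-z'\|_2<1/4$. Then $|\ip{y_{k,n}z',z'y_{k,n}}|\ge1/2$. Expand $z'$ and apply Lemma \ref{lem:AOP} with $x=V_k$ and $b_n=v^n$. We obtain a finite set $F\subseteq\Z$ and $\varepsilon>0$, both independent of $k$, such that
\begin{equation}\label{eq:window}
\liminf_{n\to\infty}\sum_{j\in F}\|E_\cP(y_{k,n}w^{-j})\|_2^2\ge\varepsilon\qquad(k\ne0).
\end{equation}

For $s\in\T$, the formula $\pi_s(k)\xi=V_k\,\xi\,\hat\sigma_s(V_k)^*$ defines a unitary representation of $\Z^2$ on $L^2(\cM)$. The projection $P_s=\Av_k\pi_s(k)$ onto the invariant vectors depends measurably on $s$ and maps $\cM$ into $\cM$. If $P_s\ne0$, there is therefore a nonzero $d\in\cM$ with $qd=d\hat\sigma_s(q)$ for all $q\in\cQ$. Then $dd^*\in\cQ'\cap\cM=\C$, so $d$ is a multiple of a unitary. Thus $P_s\neq0$ exactly when $d_s$ exists. The set of such $s$ is a measurable subgroup of $\T$, so it is either all of $\T$ or a null set. Suppose that it is null.

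Fix $s$, put $a=\hat\sigma_s(v)v^*\in\cD$, and let $p_1,p_2,\dots$ be the eigenprojections of $a$, of which there may be none. We have
$$\ip{y_{k,n},\hat\sigma_s(y_{k,n})}=\ip{a^nV_ka^{-n},\hat\sigma_s(V_k)}.$$
By \eqref{eq:coarse} for the second decomposition, $d\otimes d'\mapsto dV_kd'$ is an isometry from $L^2(\T^2)$ into $L^2(\cM)$ when $k\ne0$. The Ces\`aro means of $a^n\otimes a^{-n}$ converge to the indicator function of $\{(t,t'):a(t)=a(t')\}$, which equals $\sum_ip_i\otimes p_i$ almost everywhere. Hence
$$\Av_n\ip{y_{k,n},\hat\sigma_s(y_{k,n})}=\sum_i\ip{p_iV_kp_i,\hat\sigma_s(V_k)}=\sum_i\ip{\pi_s(k)p_i,p_i}.$$
The $i$-th term is bounded by $\tau(p_i)$. Averaging over $k$ therefore gives $\sum_i\ip{P_sp_i,p_i}$, which is zero for almost every $s$.

Finally, $\|E_\cP(yw^{-j})\|_2^2=\int_\T s^j\ip{y,\hat\sigma_s(y)}\,ds$ for all $y\in\cM$. By dominated convergence,
$$\Av_k\Av_n\|E_\cP(y_{k,n}w^{-j})\|_2^2=0\qquad(j\in\Z).$$
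This contradicts \eqref{eq:window}.
\end{proof}

\begin{prop}\label{prop:standard}
Every isomorphism of pairs from $(\cR_{\theta'}\rtimes_B\Z,L(\Z))$ to $(\cR_\theta\rtimes_A\Z,L(\Z))$ is standard.
\end{prop}
\begin{proof}
Put $\gamma_s=\Ad(d_s)\circ\hat\sigma_s$. As $\gamma_s$ fixes $\cQ$, the unitary $v^*\gamma_s(v)$ commutes with $\cQ$, so $\gamma_s(v)\in\T v$. It follows that $d_s$ normalizes $\cD$, and so $d_s\in\cD$ by Lemma \ref{lem:singular}. Thus $\hat\sigma_s(v)=\gamma_s(v)\in\T v$ for all $s$. Since $v$ generates $\cD$, we get $v\in\T w^{\pm1}$. Consequently $\gamma$ is the dual action of the second decomposition, up to inversion of $s$. In particular it is a continuous action with fixed point algebra $\cQ$.

Since $\cM$ is a factor, the operators $\xi\mapsto d_s\hat\sigma_s(\xi)$ on $L^2(\cD)$ form a projective representation of $\T$. It is continuous, because \eqref{eq:coarse} gives
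\begin{equation}\label{eq:ds}
\tau(d_s)d_s^*=E_\cD(U_1^*\gamma_s(U_1)),
\end{equation}
and this tends to $1$ in $\|\cdot\|_2$ as $s\to1$. Continuous projective representations of $\T$ lift to unitary representations \cite{Bar}. So there is a unit vector $b\in L^2(\cD)$ with $d_s\hat\sigma_s(b)\in\T b$ for all $s$. The function $|b|$ is translation invariant, so $b$ is a unitary. Now $\gamma_s=\Ad(b)\circ\hat\sigma_s\circ\Ad(b^*)$, and comparing fixed points gives $\cQ=b\cP b^*$.
\end{proof}

It remains to compare the automorphisms themselves.

\begin{prop}\label{prop:conj}
Consider the following condition on a matrix $S\in GL_2(\Z)$:
\begin{equation}\label{eq:S}
SB=AS\qquad\text{and}\qquad\theta'=\det(S)\theta\pmod\Z .
\end{equation}
\begin{enumerate}
\item If $S$ satisfies \eqref{eq:S}, then $(\cA_{\theta'},\alpha_B)$ and $(\cA_\theta,\alpha_A)$ are conjugate.
\item Let $\theta\notin\Q(\lambda_A)$, and let $\Psi:\cR_{\theta'}\to\cR_\theta$ be an isomorphism with $\Psi\alpha_B=\alpha_A\Psi$. Then $\Psi(V_k)\in\T U_{Sk}$ for all $k$, where $S$ satisfies \eqref{eq:S}.
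\end{enumerate}
\end{prop}
\begin{proof}
(1) By universality there is an isomorphism $\Psi$ with $\Psi(V_k)\in\T U_{Sk}$. Then $\Psi\alpha_B\Psi^{-1}(U_\ell)=\chi(\ell)U_{A\ell}$ for a character $\chi$ of $\Z^2$. As $A-I$ is injective, there is a character $\psi$ with $\psi\circ(A-I)=\ov\chi$. Composing $\Psi$ with $U_\ell\mapsto\psi(\ell)U_\ell$ gives a conjugacy.

(2) Write $a=\Psi(V_k)=\sum a_\ell U_\ell$ and $c=\Psi(V_1)=\sum c_mU_m$. Choose $m$ with $c_m\ne0$. Then $m\neq0$, since $\tau(c)=0$. There are scalars $z_n$ with $a\,\alpha_A^n(c)=z_n\alpha_A^n(c)\,a$, and so
$$\ip{a\,\alpha_A^n(c),U_\ell U_{A^nm}}=z_n\,e(-\theta\,\ell\wedge A^nm)\,\ip{\alpha_A^n(c)\,a,U_{A^nm}U_\ell}.$$
By mixing, both inner products tend to $a_\ell c_m$. If $a_\ell$ and $a_{\ell'}$ are nonzero, it follows that $e(\theta(\ell-\ell')\wedge A^nm)\to1$, and Lemma \ref{lem:pisot} gives $\ell=\ell'$. Thus $\Psi(V_k)\in\T U_{Sk}$ for a map $S:\Z^2\to\Z^2$, which is necessarily an additive bijection. Equivariance and the commutation relation give \eqref{eq:S}.
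\end{proof}

\begin{thm}\label{thm:Wstar}
The following are equivalent:
\begin{enumerate}
\item $(\cR_\theta\rtimes_A\Z,L(\Z))\cong(\cR_{\theta'}\rtimes_B\Z,L(\Z))$;
\item $(\cR_\theta,\alpha_A)$ is conjugate to $(\cR_{\theta'},\alpha_B)$ or to $(\cR_{\theta'},\alpha_B^{-1})$.
\end{enumerate}
If $\theta\notin\Q(\lambda_A)$, they hold if and only if $A=SB^{\pm1}S^{-1}$ and $\theta'=\det(S)\theta\pmod\Z$ for some $S\in GL_2(\Z)$.
\end{thm}
\begin{proof}
$(1)\Longrightarrow(2)$ follows from Proposition \ref{prop:standard}, and the converse is clear. For the last statement, apply Proposition \ref{prop:conj} to $B$ and to $B^{-1}$.
\end{proof}

\section{Isomorphism classes of $(\cA_\theta\rtimes_A\Z,C^*(\Z))$}

We keep the assumptions of Section 3. At the level of $C^*$-algebras the quadratic angles can be treated as well. Here $K$-theory determines $\pm\theta$ and the $GL_2(\Z)$-conjugacy class of $A$, and the point is to match the sign with the determinant.

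\begin{prop}\label{prop:Cconj}
If $\Psi:\cA_{\theta'}\to\cA_\theta$ is an isomorphism with $\Psi\alpha_B=\alpha_A\Psi$, then the matrix $S\in GL_2(\Z)$ of $K_1(\Psi)$ satisfies \eqref{eq:S}.
\end{prop}
\begin{proof}
Clearly $SB=AS$, and $\theta'=\pm\theta\pmod\Z$. If $\theta\notin\Q(\lambda_A)$, extend $\Psi$ to the weak closures and apply Proposition \ref{prop:conj}. Otherwise both angles lie in $\Q(\lambda_A)=\Q(\lambda_B)$. Put
\begin{align*}
\cC&=\{c\in\cA_\theta:\|[a,\alpha_A^n(c)]\|\to0\text{ as }n\to+\infty,\text{ for all }a\in\cA_\theta\},\\
L&=\{\ell\in\Z^2:U_\ell\in\cC\}.
\end{align*}
Then $\cC$ is a $C^*$-algebra, and $L$ is a subgroup of finite index by Lemma \ref{lem:pisot}. If $c=\sum c_\ell U_\ell\in\cC$, the inequality
$$|c_\ell|\,|e(\theta\,k\wedge A^n\ell)-1|\le\|[U_k,\alpha_A^n(c)]\|_2$$
shows that $c_\ell=0$ for $\ell\notin L$. By Fej\'er summation, $\cC$ is generated by the $U_\ell$ with $\ell\in L$. So it is an irrational rotation algebra, and $K_1(\cC)\to K_1(\cA_\theta)$ is the inclusion $L\subseteq\Z^2$.

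Choose a nonzero $\ell$ such that $V_\ell$ lies in the corresponding subalgebra of $\cA_{\theta'}$, and choose any nonzero $k$. Then $\Psi(V_\ell)\in\cC$. By Section 2.2 there are piecewise smooth paths of unitaries $c_t\in\cC$ from $\Psi(V_\ell)$ to $U_{S\ell}$, and $a_t\in\cA_\theta$ from $\Psi(V_k)$ to $U_{Sk}$. The commutators
$$z_t=a_t\,\alpha_A^n(c_t)\,a_t^*\,\alpha_A^n(c_t)^*$$
tend to $1$ as $n\to\infty$, uniformly in $t\in[0,1]$. For large $n$ we have $\frac d{dt}\tau(\log z_t)=\tau(z_t^*\dot z_t)$. This is zero, because $\tau(z_t^*\dot z_t)$ is additive under pointwise products of unitary paths. Since $z_0$ and $z_1$ are scalars, they are equal:
$$e(\theta'\,k\wedge B^n\ell)=e(\theta\,Sk\wedge A^nS\ell)=e(\det(S)\,\theta\,k\wedge B^n\ell).$$
We may choose $n$ with $k\wedge B^n\ell\ne0$, so $\theta'-\det(S)\theta$ is rational. As $\theta'=\pm\theta\pmod\Z$ and $\theta$ is irrational, it is an integer.
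\end{proof}

\begin{thm}\label{thm:Cstar}
The following are equivalent:
\begin{enumerate}
\item $(\cA_\theta\rtimes_A\Z,C^*(\Z))\cong(\cA_{\theta'}\rtimes_B\Z,C^*(\Z))$;
\item $(\cA_\theta,\alpha_A)$ is conjugate to $(\cA_{\theta'},\alpha_B)$ or to $(\cA_{\theta'},\alpha_B^{-1})$;
\item $A=SB^{\pm1}S^{-1}$ and $\theta'=\det(S)\theta\pmod\Z$ for some $S\in GL_2(\Z)$.
\end{enumerate}
\end{thm}
\begin{proof}
$(2)\Longleftrightarrow(3)$ follows from Propositions \ref{prop:conj} and \ref{prop:Cconj}, and $(2)\Longrightarrow(1)$ is clear.

$(1)\Longrightarrow(2)$: By uniqueness of the trace, the isomorphism extends to the von Neumann algebras. We use the notation of Proposition \ref{prop:standard} and take $d_s=b\,\hat\sigma_s(b)^*$. Then $d_s\to1$ in $\|\cdot\|_2$ as $s\to1$. The action $\gamma$ is point-norm continuous on the $C^*$-crossed product, so \eqref{eq:ds} shows that $d_s\to1$ in norm. This means that $\|\hat\sigma_s(b)-b\|\to0$, so $b\in C(\T)=C^*(w)$. Therefore $\Ad(b^*)$ preserves the $C^*$-crossed product. It carries $\cA_{\theta'}$, the fixed point algebra of $\gamma$, onto $\cA_\theta$, the fixed point algebra of $\hat\sigma$. Since $v\in\T w^{\pm1}$, this is the required conjugacy.
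\end{proof}

\begin{rem}
For $A=\left(\begin{smallmatrix}7&-1\\1&0\end{smallmatrix}\right)$ and $B=\left(\begin{smallmatrix}-3&-1\\1&0\end{smallmatrix}\right)$, both $I-A^{-1}$ and $I-B^{-1}$ have invariant factors $1$ and $5$. Hence $\cA_\theta\rtimes_A\Z\cong\cA_\theta\rtimes_B\Z$ by \cite{BCHL}. No such isomorphism respects $C^*(\Z)$.
\end{rem}

\section{Isomorphism classes of $(L^\infty(X)\rtimes G,L(G))$}

In this section $\sigma$ is a free weakly mixing action of a countably infinite abelian group $G$ on $\cP=L^\infty(X)$, and $\cM$, $\cD$, $u_g$ are as in Section 2.1. We suppose that the factor $\cM$ has a second decomposition $\cM=\cQ\rtimes H$, where $\cQ=L^\infty(Y)$ and the canonical unitaries $v_h$ generate $\cD$. The group $H$ is then infinite, and its action $\rho$ is weakly mixing by Lemma \ref{lem:singular}.

The identification $L^\infty(\widehat G)=\cD=L^\infty(\widehat H)$ is implemented by a Borel bijection $\phi:\widehat G\to\widehat H$ preserving Haar measure. Thus $v_h$ is the function $t\mapsto\phi(t)(h)$. We write both dual groups additively. Our first goal is to show that $v_h\in\T u_G$, that is, each $v_h$ is a scalar multiple of some $u_g$.

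Let $\cK=L^2(\cM)\otimes_\cD L^2(\cM)$ be the Hilbert space spanned by symbols $x\otimes y$, for $x,y\in\cM$, with
$$\ip{x\otimes y,x'\otimes y'}=\tau(y'^*E_\cD(x'^*x)y).$$
It depends only on the pair, and $xd\otimes y=x\otimes dy$ for $d\in\cD$. The map $p\otimes p'u_g\mapsto p\otimes p'\otimes\delta_g$ identifies $\cK$ with $L^2(\cP)\otimes L^2(\cP)\otimes\ell^2(G)$. There is a similar identification for the second decomposition. In particular there is a unitary $\Sigma$ on $\cK$ with
$$\Sigma(q\otimes q'v_h)=q'\otimes qv_h\qquad(q,q'\in\cQ,\ h\in H).$$

\begin{lem}\label{lem:flip}
For all $x_1,\dots,x_4\in\cM$ we have
$$\Av_h\tau(x_1\,v_hx_2v_h^*\,x_3\,v_hx_4v_h^*)=\ip{\Sigma(x_1\otimes x_2),x_4^*\otimes x_3^*}.$$
\end{lem}
\begin{proof}
On bounded sets, the trace on the left and the inner product on the right are $\|\cdot\|_2$-continuous in the $x_i$, uniformly in $h$. By Kaplansky's theorem and linearity we may assume that $x_i=q_iv_{h_i}$ with $q_i\in\cQ$. Both sides vanish unless $\sum h_i=0$. In that case, since $\cQ$ is abelian, the trace on the left is
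$$\tau\big(q_1\rho_{h_1+h_2}(q_3)\cdot\rho_{h+h_1}(q_2\,\rho_{h_2+h_3}(q_4))\big).$$
By the mean ergodic theorem its average is $\tau(q_1\rho_{h_1+h_2}(q_3))\,\tau(q_2\rho_{h_2+h_3}(q_4))$. This equals the right-hand side.
\end{proof}

Next we compute the same average in the first decomposition. We need Austin's theorem \cite{Aus}: for every $\varepsilon>0$, a free ergodic action of a countably infinite amenable group is isomorphic to the product of a Bernoulli shift and an action of entropy less than $\varepsilon$.

\begin{prop}\label{prop:positive}
If $\sigma$ has positive entropy, then $v_h\in\T u_G$ for all $h\in H$.
\end{prop}
\begin{proof}
By Austin's theorem we may write $X=X_1^G\times X_0$, where $X_1^G$ is a nontrivial Bernoulli shift. Let $f$ be a bounded real function of the coordinate at $0\in G$, with $\tau(f)=0$ and $\|f\|_2=1$. Its translates $\sigma_g(f)$ are orthonormal. For $s\in\widehat G$ put
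$$\Pi_s=\{(t_1,t_2,t_3)\in\widehat G^3:\phi(t_1-t_2+t_3-s)=\phi(t_1)-\phi(t_2)+\phi(t_3)\}.$$
These sets are pairwise disjoint, so all but countably many are null. The characters of $\widehat G^3$ are listed, without repetition, by
$$\chi_{p,q,k}(t_1,t_2,t_3)=t_1(q)\,\ov{t_2(p+q-k)}\,t_3(p)\qquad(p,q,k\in G).$$
We claim that
\begin{equation}\label{eq:main}
\Sigma(f\otimes f)=\sum_{p,q,k\in G}\Big(\int_{\Pi_0}\chi_{p,q,k}\Big)\,\sigma_{-q}(f)\otimes\sigma_{-p}(f)u_{-k}.
\end{equation}

Let us first see that this suffices. The vectors in the sum are orthonormal. By Parseval's identity the sum converges, and its squared norm is the measure of $\Pi_0$. The left-hand side has norm one, so $\Pi_0$ is conull. Therefore
$$\sum_g|\hat v_h(g)|^4=\int_{\widehat G^3}v_h(t_1)\ov{v_h(t_2)}v_h(t_3)\ov{v_h(t_1-t_2+t_3)}\,dt=1=\sum_g|\hat v_h(g)|^2 ,$$
and $v_h$ has only one nonzero Fourier coefficient.

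To prove \eqref{eq:main}, fix $k\in G$ and $a,a'\in L^\infty(X_0)$. Fix also bounded functions $c,c'$ on $X_1^G$ depending only on the coordinates in a finite set $J\ni0$. Put $x_3=u_kca$ and $x_4=c'a'$. The vectors $x_4^*\otimes x_3^*$ obtained in this way are total in $\cK$, so it is enough to pair \eqref{eq:main} with them. For $b_1,\dots,b_4\in\cD$ define
\begin{align*}
T(b_1,\dots,b_4)&=\tau(f\,b_1\,f\,b_2^*\,x_3\,b_3\,x_4\,b_4^*),\\
T'(b_1,\dots,b_4)&=\sum_{p,q}\tau(f\sigma_p(c))\,\tau(f\sigma_q(c'))\,T_{p,q}(b_1,\dots,b_4),
\end{align*}
where $T_{p,q}(b_1,\dots,b_4)$ is
$$\sum_g\tau(a\sigma_{g-p}(a'))\;\hat b_1(g-q)\,\ov{\hat b_2(g-p-q+k)}\,\hat b_3(g-p)\,\ov{\hat b_4(g)}.$$
The sum over $p,q$ is finite. Both $T$ and $T'$ are bounded by a constant times $\prod\|b_i\|$, and both are separately $\|\cdot\|_2$-continuous.

We compare them at $b_i=u_{g_i}$, where all $g_i$ lie outside $F=(J-J)\cup(k+J)$. Put $p=g_1-g_2+k$ and $q=g_4-g_1$. Both forms vanish unless $g_4=p+g_3$, and then
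$$T=\tau\big(f\sigma_p(c)\cdot\sigma_{g_1}(f)\sigma_{g_4}(c')\big)\,\tau(a\sigma_{g_3}(a')).$$
The choice of $F$ makes the sets $\{0\}\cup(p+J)$ and $\{g_1\}\cup(g_4+J)$ disjoint. By independence the first trace is $\tau(f\sigma_p(c))\,\tau(f\sigma_q(c'))$, so $T=T'$. By linearity and continuity, $T=T'$ whenever the Fourier coefficients of all four arguments vanish on $F$. The $v_h$ are orthonormal and so tend weakly to $0$. Hence \eqref{eq:trunc} gives
\begin{equation}\label{eq:TT}
T(v_h,v_h,v_h,v_h)-T'(v_h,v_h,v_h,v_h)\longrightarrow0\qquad(h\to\infty).
\end{equation}

Write $\tau(a\sigma_g(a'))=\int_{\widehat G}s(g)\,d\kappa(s)$ for a complex measure $\kappa$. By weak mixing, the only possible atom of $\kappa$ is $0$, and its mass is $\tau(a)\tau(a')$. For $b\in\cD$, Fourier expansion shows that $T_{p,q}(b,b,b,b)$ equals
$$\int_{\widehat G}\ov{s(p)}\int_{\widehat G^3}\chi_{p,q,k}(t)\,b(t_1)\ov{b(t_2)}b(t_3)\ov{b(t_1-t_2+t_3-s)}\,dt\,d\kappa(s).$$
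For $b=v_h$, the product of the four values of $b$ is the character
$$\phi(t_1)-\phi(t_2)+\phi(t_3)-\phi(t_1-t_2+t_3-s)\in\widehat H$$
evaluated at $h$. Its average over $h$ is the indicator function of $\Pi_s$. Only countably many $\Pi_s$ have positive measure, and $\kappa$ has no atom other than $0$. So by dominated convergence
$$\Av_hT_{p,q}(v_h,v_h,v_h,v_h)=\tau(a)\tau(a')\int_{\Pi_0}\chi_{p,q,k}.$$
Combining this with \eqref{eq:TT} and Lemma \ref{lem:flip}, we get
$$\ip{\Sigma(f\otimes f),x_4^*\otimes x_3^*}=\sum_{p,q}\tau(f\sigma_p(ca))\,\tau(f\sigma_q(c'a'))\int_{\Pi_0}\chi_{p,q,k}.$$
Since $x_4^*\otimes x_3^*=(c'a')^*\otimes(ca)^*u_{-k}$, this is the inner product of the right-hand side of \eqref{eq:main} with $x_4^*\otimes x_3^*$. The claim follows.
\end{proof}

Under the spectral hypothesis, the bimodule structure of $\cK$ already determines the group.

\begin{prop}\label{prop:spectral}
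If the representation of $G$ on $L^2_0(\cP)\otimes L^2_0(\cP)$ has multiplicity at most two, then $v_h\in\T u_G$ for all $h\in H$.
\end{prop}
\begin{proof}
Let $\mu$ be a probability measure on $\widehat G$ of the maximal spectral type of $L^2_0(\cP)$. It has no atoms. The multiplicity of $L^2(\mu\times\mu)$ at $s$ is the dimension of the $L^2$-space of the conditional measure on $\{\xi+\eta=s\}$. So the addition map is at most two-to-one on a $\mu\times\mu$-conull Borel set.

Let $\cK_0\subseteq\cK$ be the closed span of the $x\otimes y$ with $E_\cD(x)=E_\cD(y)=0$. It carries three commuting normal representations of $\cD$, which send $x\otimes y$ to $dx\otimes y$, to $x\otimes dy$ and to $x\otimes yd$. In the first decomposition $\cK_0=L^2_0(\cP)\otimes L^2_0(\cP)\otimes L^2(\widehat G)$. So the joint spectral type of these representations is the distribution $m$ of
$$(t_1,t_2,t_3)=(t+\xi+\eta,\ t+\eta,\ t),$$
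where $t,\xi,\eta$ are independent, $t$ is Haar distributed, and $\xi,\eta$ have distribution $\mu$. The projection to $(t_1,t_3)$ is at most two-to-one on an $m$-conull set. The involution
$$r(t_1,t_2,t_3)=(t_1,\ t_1-t_2+t_3,\ t_3)$$
exchanges $\xi$ and $\eta$. It therefore preserves $m$, and its fixed points form a null set.

The joint spectral type depends only on the pair, and $\rho$ is also weakly mixing. So the involution
$$r'(t_1,t_2,t_3)=\big(t_1,\ \phi^{-1}(\phi(t_1)-\phi(t_2)+\phi(t_3)),\ t_3\big)$$
preserves the class of $m$, and its fixed points form a null set too. Both involutions preserve the fibres of the two-to-one projection. Hence $r=r'$ almost everywhere.

This says that
$$\hat\sigma_\eta\big(\hat\sigma_\xi(v_h)v_h^*\big)=\hat\sigma_\xi(v_h)v_h^*$$
for $\mu\times\mu$-almost all $(\xi,\eta)$, and so by continuity for all $\xi,\eta$ in the support of $\mu$. Since $\sigma$ is faithful, this support generates a dense subgroup of $\widehat G$. Thus $\hat\sigma_\xi(v_h)v_h^*$ is a scalar for $\xi$ in the support, and then for all $\xi\in\widehat G$. Therefore $v_h\in\T u_G$.
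\end{proof}

Our second goal is to recover the action once the group is known. No assumption on the entropy or the spectrum is needed for this.

\begin{prop}\label{prop:action}
Suppose that $H=G$ and $v_g=u_g$ for all $g$. Then $\rho$ is conjugate to $\sigma$. If moreover $\cP$ contains a real function $f$ with orthonormal translates, then $\cQ=b\cP b^*$ for a unitary $b\in\cD$.
\end{prop}
\begin{proof}
Identify $L^2(\cM)$ with $\ell^2(G)\otimes L^2(\cP)$ by $u_gp\mapsto\delta_g\otimes p$. Then $\cM\subseteq B(\ell^2(G))\,\ov\otimes\,\cP$. The automorphism $\id\otimes\sigma_g$ restricts to $\Ad(u_g)$ on $\cM$, as one checks on $\cP$ and on the $u_k$.

Let $\cN$ be the von Neumann algebra generated by $\cQ$ and $1\otimes\cP$. It is abelian, because $1\otimes\cP$ is the centre of $B(\ell^2(G))\,\ov\otimes\,\cP$. It is also invariant under $\id\otimes\sigma$. By the mean ergodic theorem, the averages of $(\id\otimes\sigma_g)(x)$ converge weakly to $(\id\otimes\tau)(x)\otimes1$. Hence the abelian von Neumann algebra
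$$\cZ=\{z\in B(\ell^2(G)):z\otimes1\in\cN\}$$
contains the slices $S_p(y)=(\id\otimes\tau)((1\otimes p)y)$ for all $p\in\cP$ and $y\in\cQ$. It follows that $\cQ\subseteq\cZ\,\ov\otimes\,\cP$.

Write $\cZ=L^\infty(Z)$, and regard $y\in\cQ$ as a function $z\mapsto\Psi_z(y)\in\cP$. We have $\Psi_z(\rho_g(y))=\sigma_g(\Psi_z(y))$ almost everywhere. Also $(\id\otimes\tau)(y)=\tau(y)1$, by ergodicity of $\rho$. Apply these identities to a countable, weakly dense, $\rho$-invariant $*$-subalgebra of $\cQ$ over $\Q(i)$. We see that for almost every $z$, the map $\Psi_z$ defines a trace preserving equivariant embedding $\cQ\to\cP$.

Decompose $\ell^2(G)=\int^\oplus\mathcal H_z\,dz$ over $\cZ$, with $\mathcal H_z\neq0$. The vectors $yu_g=y(\delta_g\otimes1)$, for $y\in\cQ$ and $g\in G$, are total in $L^2(\cM)$. They lie in $\int^\oplus\mathcal H_z\otimes L^2(\Psi_z(\cQ))\,dz$. So $\Psi_z$ is surjective for almost every $z$, which proves the first statement.

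Now let $f$ be as in the second statement. For $y=\sum_ky_ku_k\in\cQ$, the $(k+g,g)$ entry of $S_f(y)$ is $\tau(\sigma_{k+g}(f)y_k)$. By Bessel's inequality $S_f(y)$ is a Hilbert--Schmidt operator. It is nonzero for some $y\in\cQ$, since otherwise $f$ would be orthogonal to the total set $\cQ\cD$. Thus $\cZ$ contains a nonzero compact operator, and so it has a common unit eigenvector $b\in\ell^2(G)=L^2(\cD)$.

Slicing with the corresponding character of $\cZ$ gives a $*$-homomorphism $\Psi:\cQ\to\cP$ with $yb=b\Psi(y)$ for $y\in\cQ$. Then $bb^*\in L^1(\cD)$ commutes with $\cQ$ and with $\cD$, so it is a scalar. Hence $b$ is a unitary and $b^*\cQ b\subseteq\cP$. Equality holds because $(b^*\cQ b)\cD$ is total in $L^2(\cM)$.
\end{proof}

\begin{thm}\label{thm:NS}
Let $G\curvearrowright X$ be a free weakly mixing action of a countably infinite abelian group, satisfying (a) or (b) of Theorem \ref{thm:C}. Let $H\curvearrowright Y$ be any action of a countable abelian group. The following are equivalent:
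\begin{enumerate}
\item $(L^\infty(X)\rtimes G,L(G))\cong(L^\infty(Y)\rtimes H,L(H))$;
\item the actions are conjugate with respect to some isomorphism $H\cong G$.
\end{enumerate}
In case (a), every isomorphism of pairs is standard.
\end{thm}
\begin{proof}
$(2)\Longrightarrow(1)$ is clear.

$(1)\Longrightarrow(2)$: Identify the pairs. By Proposition \ref{prop:positive} or Proposition \ref{prop:spectral}, we have $v_h=\chi(h)u_{\delta(h)}$ for a character $\chi$ of $H$ and a homomorphism $\delta:H\to G$. The $v_h$ form an orthonormal basis of $L^2(\cD)$, so $\delta$ is bijective. Replacing $v_h$ by $\ov{\chi(h)}v_h$ changes neither $\cQ$ nor $\rho$. After identifying $H$ with $G$ through $\delta$, Proposition \ref{prop:action} gives the conjugacy. In case (a), its second statement applies to the function $f$ from the proof of Proposition \ref{prop:positive}.
\end{proof}

\begin{cor}\label{cor:entropy}
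Free weakly mixing actions of countably infinite abelian groups with isomorphic pairs have the same entropy. In particular, the masas of two Bernoulli shifts over $\Z$ are conjugate if and only if the shifts have the same entropy.
\end{cor}
\begin{proof}
If one of the actions has positive entropy, they are conjugate by Theorem \ref{thm:NS}. Otherwise both entropies are zero. The converse for Bernoulli shifts is Ornstein's theorem \cite{Orn}.
\end{proof}

\begin{rem}
Theorem \ref{thm:NS} also supplies the case $\theta=\theta'=0$ of the problem of Section 3. Hyperbolic automorphisms of $\T^2$ are classified up to measurable conjugacy by their entropy $\log|\lambda_A|$ \cite{AW}. Hence the pairs $(L^\infty(\T^2)\rtimes_A\Z,L(\Z))$ are classified by $|\tr(A)|$ alone. By contrast, Theorem \ref{thm:Wstar} shows that for $\theta\notin\Q(\lambda_A)$ the pair remembers the integral conjugacy class of $A^{\pm1}$.
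\end{rem}

\end{document}
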